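\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\less}{\smallsetminus}
\newcommand{\id}{{\rm id}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\TA}{{\widetilde A}}
\newcommand{\er}{\hfill$\Diamond$}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\it #2}\smallskip}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\title{The homotopy classification of branched coverings in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{branched covering, degree, concordance, reduction, PL manifold}
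\subjclass[2020]{57M12, 57Q60, 55M25}

\begin{document}

\begin{abstract}
Edmonds showed in 1979 that a map between closed oriented $3$-manifolds is homotopic to a branched covering if it is onto on fundamental groups and has degree at least three. We prove this in every dimension $n\ge 3$ with the threshold $n$, which is optimal for every closed oriented target. The manifolds need not be smoothable or orientable, and the covering may be prescribed on the boundary. It follows that the block space of branched coverings of degree $d$ in such a homotopy class approximates the space of maps up to dimension $d-n$.

One step of the proof resembles the way in which McDuff and Wehrheim break the local symmetry of a Kuranishi atlas. We choose a sheet separately over each piece of a reduction, remove all of these sheets, and then cancel the handles that this creates.
\end{abstract}

\maketitle
\tableofcontents

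\section{Introduction}

\subsection{Overview}\label{ss:over}

A branched covering of $n$-manifolds is a finite-to-one PL map that is an ordinary covering away from a set of codimension two. This paper is about two basic questions: which homotopy classes of maps $M\to N$ contain a branched covering, and how unique is that covering?

Alexander \cite{Al} proved that every closed oriented PL $n$-manifold is a branched covering of $S^n$, with no control on the degree. In dimension three, Hilden, Hirsch and Montesinos \cite{Hil,Hir,Mo1} lowered the degree to three. Berstein and Edmonds \cite{BE2} then proved extension theorems for coverings given on a boundary (see also \cite{PRW}), and Edmonds \cite{Ed} showed that every $\pi_1$-surjective map of degree at least three between closed oriented $3$-manifolds is homotopic to a branched covering. In dimension four there are results for particular targets: $S^4$ \cite{Pi}, punctured spheres \cite{PZ1}, and $\C P^2$ and some related manifolds \cite{PZ2}. In higher dimensions, Pankka and Wu \cite{PW} have an extension theorem for a special class of boundary maps, and there are lower bounds on the degree \cite{BE1,Gu}. Hughes, Kjuchukova and Miller \cite{HKM} record that for $n\ge 5$ it is open whether one fixed degree suffices even when the target is $S^n$.

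We treat all dimensions and all targets. Call a map $f:M\to N$ {\bf oriented} if it comes with an identification of the orientation system of $M$ with the pullback of that of $N$. Such a map has an integer degree, and every map between oriented manifolds is oriented.

\medskip\noindent{\bf Theorem A.} {\it Let $f:(M,\p M)\to(N,\p N)$ be an oriented map of degree $d\ge n$ between compact connected PL manifolds of dimension $n\ge3$. Suppose that $f$ is surjective on fundamental groups and that $f:\p M\to\p N$ is a branched covering. Then $f$ is homotopic, relative to $\p M$, to a branched covering. If $M$ is closed, this covering can be taken to be simple.}
\medskip

Here simple means that the monodromy around a generic point of the branch set is a transposition. No simplicity or connectedness is assumed on the boundary. If $M$ is closed and $f_*\pi_1(M)$ has index $j$, one can apply the theorem to the lift of $f$, provided that $d/j\ge n$.

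The freedom to prescribe the boundary also answers the uniqueness question. For closed $M,N$, let $\Br(M,N)$ be the semisimplicial set whose $k$-simplices are the branched coverings $M\times\Delta^k\to N\times\Delta^k$ that respect the faces of $\Delta^k$. A $1$-simplex is called a {\bf concordance}. Projection to $N$ gives a map from $\Br(M,N)$ to the space of continuous maps. We write $\Map_f(M,N)$ for the component of $f$, and $\Br_f(M,N)$ for the part of $\Br(M,N)$ above it.

\medskip\noindent{\bf Theorem B.} {\it Let $f:M\to N$ be a $\pi_1$-surjective map of degree $d\ge n$ between closed connected oriented PL manifolds of dimension $n\ge 3$. Then
$$\Br_f(M,N)\longrightarrow\Map_f(M,N)$$
is $(d-n)$-connected. In particular, if $d>n$ then the homotopy class of $f$ contains exactly one concordance class of branched coverings.}
\medskip

This can be compared with the classification of branched coverings of surfaces by Gabai and Kazez \cite{GK}, and with Segal's theorem \cite{Se} on spaces of rational functions. The next result shows that the range in Theorem~A cannot be enlarged. It also shows that a threshold linear in $n$ is needed even for highly connected maps.

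\medskip\noindent{\bf Proposition C.} {\it
\begin{enumerate}
\item[(i)] For every closed connected oriented $N$ of dimension $n\ge 3$ and every $1\le d<n$, some $\pi_1$-surjective map of degree $d$ to $N$ is not homotopic to a branched covering.
\item[(ii)] If $p$ is an odd prime and $n=4p-4$, there is a closed $(\frac n2-1)$-connected $n$-manifold that has no branched covering onto $S^n$ of degree less than $\frac n4+1$.
\end{enumerate}}
\medskip

Part (i) is an application of the transfer argument of \cite{BE1}, and part (ii) combines this transfer with a Steenrod operation. Consequences of Theorem~A for particular targets are listed in Corollary~\ref{cor:targets}.

\subsection{Outline of the construction}

Part of the strategy resembles the construction of virtual cycles by McDuff and Wehrheim \cite{MW}. They need a transverse perturbation that in general cannot be invariant under the local isotropy groups. So they shrink their charts to a {\it reduction}, {\it prune} away the symmetries, and make single valued choices. The result is a weighted branched manifold, whose weights compensate for the lost symmetry.

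The inverse of a branched covering of degree $d$ is a multivalued map with weights in $\frac1d\Z$, and its monodromy plays the part of isotropy. To lower the degree we must select a sheet, which cannot be done invariantly. We therefore make different choices on the pieces of a reduction and keep all of them where the pieces meet. In our case the lost symmetry is paid for by $1$-handles, and these can be cancelled. No theorem from \cite{MW} is used. The main steps are as follows.

\begin{itemize}
\item In \S\ref{s:mod} we modify a covering one dual cell at a time, moving different sheets over the same cell independently. This turns a {\bf tame} covering, whose local degree is $r$ only in codimension at least $r$, into a {\bf generic} one, for which the same bound holds for the total number of ramified sheets.

\item A generic covering of $S^m$ of degree at least $m+1$ has at least $j+1$ unramified sheets over each $j$-simplex. In \S\ref{ss:red} we use this to cut $S^m$ into balls with pairwise disjoint lifts. This count is the source of the threshold in Theorem~A.

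\item Deleting these lifts and closing up the holes gives the {\bf pruned covering} of \S\ref{ss:prune}. Its degree is lower by one, and its total space has changed only by $1$-handles.

\item In \S\ref{ss:cancel} we cancel these handles by surgery on loops that double cover arcs. This kind of surgery is due to Montesinos \cite{Mo1,Mo2}. Three sheets are enough to put the required loops in this position.

\item All of these moves are realized by tame cobordisms. Applied to links, they make any covering tame (\S\ref{ss:tame}). Starting from Alexander's covering, we then obtain Theorem~A when the target is a ball (\S\ref{ss:ball}).

\item For a general target we add $1$-handles to $M$ until the preimages of the dual cells of $N$ are suitably connected. We then build the covering cell by cell and cancel the handles once more (\S\ref{ss:A}).
\end{itemize}

Two elementary combinatorial lemmas are proved in Appendix~\ref{app}. We use the basic results of PL topology in \cite{RS} freely.

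\section{Branched coverings and their modifications}\label{s:mod}

This section sets up notation and establishes the general position result, Lemma~\ref{le:gp}. Manifolds are compact and PL, and $I=[0,1]$. A polyhedron of negative dimension is empty.

\subsection{Local degrees}

\begin{defn}
An oriented PL map $f:M\to N$ of $m$-manifolds is a {\bf branched covering}, or simply a {\bf covering}, if $f^{-1}(\p N)=\p M$, if $f$ is finite-to-one, and if $f$ preserves local orientations on the $m$-simplices of a triangulation that makes it simplicial. The {\bf local degree} $\deg_xf\ge1$ is the number of preimages near $x$ of a generic point near $f(x)$.
\end{defn}

We recall the standard facts. The local degrees in each fiber add up to the degree. At a boundary point the local degree equals that of $f|_{\p M}$. The map is a local homeomorphism exactly where $\deg_xf=1$; the other points are called {\bf ramified}, and their image is the {\bf branch set}, which has codimension at least two. Conversely, a finite-to-one PL map with $f^{-1}(\p N)=\p M$ that is a local homeomorphism outside codimension two is a branched covering for the pullback orientation. We write
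$$
u_f(y):=\sum\bigl\{\deg_xf \;\big|\; f(x)=y,\ \deg_xf\ge2\bigr\}
$$
for the number of ramified sheets over $y$.

\begin{defn}
A covering $f$ of dimension $m$ is
\begin{itemize}
\item {\bf tame} if $\dim\{x\,|\,\deg_xf\ge r\}\le m-r$ for all $r\ge2$, and its restriction to the boundary is also tame;
\item {\bf generic} if it has no boundary and $\dim\{y\,|\,u_f(y)\ge s\}\le m-s$ for all $s\ge2$.
\end{itemize}
A {\bf cobordism} between two coverings of a closed manifold $N$ is a covering $W\to N\times I$ that restricts to them over the two ends. It is a {\bf concordance} if $W=V\times I$, with the two coverings defined on $V\times\{0\}$ and $V\times\{1\}$.
\end{defn}

Generic coverings are tame and simple. Tame cobordisms can be stacked, and concordant coverings are homotopic.

It is convenient to handle boundaries by coning them off. A {\bf marked covering} $f:V\to N$ is allowed to have one exceptional point $v\in V$, with image $\bar v$. Away from these points $V$ and $N$ are manifolds without boundary. Near $v$, the map $f$ is required to be the cone on a generic covering between closed, possibly disconnected, manifolds. We only meet two cases: either $N=S^m$, or $f^{-1}(\bar v)=\{v\}$. We use the following conventions.
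\begin{itemize}
\item A marked covering is tame if the inequalities hold on $V\less\{v\}$.
\item It is generic if the inequalities hold on $N\less\{\bar v\}$ and every preimage of $\bar v$ other than $v$ is unramified.
\item Cobordisms of marked coverings are products near $v\times I$, and this arc is ignored when we speak of tameness.
\end{itemize}
From here to the end of \S\ref{ss:tame}, a covering $f:V\to N$ is either marked or a covering of closed manifolds. In the second case all references to $v$ should be omitted.

\subsection{Dual cells and general position}

Triangulate so that $f:V\to N$ is simplicial, with $v$ a vertex. For a simplex $\sigma$ let $D(\sigma)$ be its dual cell in the barycentric subdivision. Apart from $D(v)$ and possibly $D(\bar v)$, this is a ball of dimension $m-\dim\sigma$ whose boundary is the union of the cells $D(\sigma')$ with $\sigma'>\sigma$. The map $f:D(\sigma)\to D(f\sigma)$ is the cone on its boundary map. Its degree $\deg_\sigma$ is the local degree of $f$ along the interior of $\sigma$.

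A simplex $\rho\ge\sigma$ meets $D(\sigma)$ in dimension $\dim\rho-\dim\sigma$. So if $f$ is tame, then its restriction to each cell other than $D(v)$ is tame, and
\begin{equation}\label{eq:degcell}
\deg_\sigma=1\quad\text{or}\quad \deg_\sigma\le\dim D(\sigma)\qquad\text{for }\sigma\ne v.
\end{equation}
The cells $D(\sigma)$ with $v\in\sigma$ are called {\bf frozen}. Their union is $D(v)$.

\begin{defn}
A {\bf modification} of $f$ is a map $f':V\to N$ that equals $f$ on the frozen cells, and restricts on each other cell to a branched covering $D(\sigma)\to D(f\sigma)$ with the same orientation as $f$. It is a {\bf tame modification} if these restrictions are tame.
\end{defn}

A modification is a covering of the same degree as $f$. Modifications can be built by induction on dimension: once $f'$ is defined on the cells of lower dimension, it gives a covering of spheres $\p D(\sigma)\to\p D(f\sigma)$ of degree $\deg_\sigma$, and any extension to a covering of balls may be used.

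\begin{lemma}\label{le:mod}
Let $f'$ be a modification of $f$.
\begin{enumerate}
\item[(i)] The local degree of $f'$ at a point is the same whether it is computed in $V$, in a cell, or in the boundary of a cell. Hence $f'$ is tame on the boundary of any cell on whose proper faces it is tame, and a tame modification is a tame covering.
\item[(ii)] $f'$ is concordant to $f$. If $f$ is tame and $f'$ is a tame modification, the concordance is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be an interior point of $D(\sigma)$. The cells that contain $x$ are the $D(\rho)$ with $\rho\le\sigma$, and they have distinct images. Let $\rho<\rho'\le\sigma$ with $\dim\rho'=\dim\rho+1$. The local degree at $x$ in $D(\rho)$ equals that in $\p D(\rho)$. The latter can be computed at a generic point of $D(f\rho')$, whose preimages near $x$ all lie in $D(\rho')$. So the local degrees in $D(\rho)$, $\p D(\rho)$ and $D(\rho')$ agree. In the same way, the local degree in $V$ is that in any top dimensional cell containing $x$. This proves (i).

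For (ii), use $f$ on $V\times\{0\}$, $f'$ on $V\times\{1\}$, and $f\times\id$ on $D(v)\times I$. Extend over the other balls $D(\sigma)\times I$ by coning, in order of increasing dimension. The argument for (i) applies to these product cells. The cone on a tame covering of a $k$-sphere is tame if its degree is at most $k+1$. Here $k=\dim D(\sigma)$ and the degree is $\deg_\sigma$, so the last claim follows from \eqref{eq:degcell}.
\end{proof}

Moving the branch set inside the target would never separate two ramified sheets that lie over the same points. In the next proof we move each sheet by itself.

\begin{lemma}\label{le:gp}
Every tame covering has a tame modification that is generic.
\end{lemma}

\begin{proof}
We define $f'$ over the cells $D(\tau)$ of $N$ by induction on $k=\dim D(\tau)$, so that
\begin{equation}\label{eq:gp}
\dim\bigl(\{u_{f'}\ge s\}\cap{\rm int}\,D(\tau)\bigr)\le k-s\qquad\text{for all }s\ge 2,
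\end{equation}
where the point $\bar v$ is disregarded. The union of the frozen cells over $D(\tau)$ satisfies this inequality, because $f$ is the cone on a generic covering near $v$.

For each other cell $D(\sigma)$ over $D(\tau)$, let $c_\sigma$ be the cone on the map already defined on $\p D(\sigma)$. Then $c_\sigma$ by itself satisfies \eqref{eq:gp}. Away from the apex this follows from the induction hypothesis and Lemma~\ref{le:mod}~(i), and at the apex it follows from \eqref{eq:degcell}.

Now take these cells one at a time and define $f':=\phi_\sigma\circ c_\sigma$ on $D(\sigma)$, where $\phi_\sigma$ is a homeomorphism of $D(\tau)$ that fixes the boundary. Choose $\phi_\sigma$ so that in the interior of $D(\tau)$ the polyhedra $\phi_\sigma\{u_{c_\sigma}\ge a\}$ are in general position with respect to $\bar v$ and to the polyhedra $\{u\ge b\}$ of the union of the frozen cells and the cells already treated. To obtain $\phi_\sigma$, identify $D(\tau)$ with a convex cell and move the interior vertices of a fine triangulation generically. Since $u$ is additive under disjoint unions and codimensions add in general position, \eqref{eq:gp} is preserved. Moreover no new ramified point lies over $\bar v$. Finally, \eqref{eq:gp} implies that $f'$ is generic and is tame on each cell that is not frozen.
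\end{proof}

\section{Removing a sheet}

In this section we lower the degree of a tame covering of the sphere without changing its total space. The main result is Theorem~\ref{thm:destab}. The cancellation results in \S\ref{ss:cancel} are proved for general targets, since they are needed again in \S\ref{ss:A}.

\subsection{Reductions}\label{ss:red}

\begin{defn}
A {\bf reduction} of a covering $f:V\to S^m$ consists of a triangulation $T$ of $S^m$ and, for each vertex $w$ of $T$, a lift $\TA_w\subset V\less\{v\}$ of the dual cell $A_w:=D(w)$, such that
\begin{enumerate}
\item[(i)] $f$ maps $\TA_w$ homeomorphically onto $A_w$ and is unramified along $\TA_w$;
\item[(ii)] the balls $\TA_w$ are pairwise disjoint.
\end{enumerate}
\end{defn}

Thus a reduction chooses a sheet over each ball $A_w$, and the choices are required to be different wherever two balls meet.

\begin{prop}\label{prop:red}
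Let $f:V\to S^m$ be generic of degree $D+1$, where $D\ge m$ and $D\ge\deg_vf$. Then $f$ has a reduction.
\end{prop}

\begin{proof}
Make $f$ simplicial, and let $T_0$ be the triangulation of $S^m$. For $\tau\in T_0$ let $\Sh(\tau)$ be the set of simplices $\sigma\ne v$ over $\tau$ with $\deg_\sigma=1$. Each of them determines an unramified lift of the open star of $\tau$, and different elements give disjoint lifts. Hence there are compatible injections $\Sh(\tau)\to\Sh(\tau')$ for $\tau<\tau'$.

If $\tau\ne\bar v$, then genericity gives $u_f\le m-\dim\tau$ on the interior of $\tau$, so that
\begin{equation}\label{eq:count}
|\Sh(\tau)|\;\ge\;D+1-(m-\dim\tau)\;\ge\;\dim\tau+1 .
\end{equation}
The bound $|\Sh(\tau)|\ge\dim\tau+1$ also holds for $\tau=\bar v$, because $v$ is not the only preimage of $\bar v$ and the others are unramified.

We now retriangulate the simplices $\tau\in T_0$ in order of increasing dimension, and colour each new interior vertex of $\tau$ by an element of $\Sh(\tau)$. The vertices in $\p\tau$ are coloured by elements of $\Sh(\tau)$ through the injections above. We require that adjacent vertices in $\tau$ have different colours. If this holds on $\p\tau$, then \eqref{eq:count} and Lemma~\ref{le:colour} provide an extension over $\tau$. Let $T$ be the resulting triangulation of $S^m$.

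If the vertex $w$ of $T$ is interior to $\tau\in T_0$, then $A_w$ lies in the open star of $\tau$. So the colour of $w$ determines a lift $\TA_w$ that satisfies (i). Suppose that $y\in A_w\cap A_{w'}$ with $w\ne w'$, and that $y$ is interior to $\tau'\in T_0$. Then $w,w'$ span an edge of $T$ inside $\tau'$. Their colours in $\Sh(\tau')$ differ, so they give different lifts of $y$. This proves (ii).
\end{proof}

\subsection{Pruned coverings}\label{ss:prune}

Given a reduction, remove the interiors of the balls $\TA_w$ from $V$, and identify points of $\bigsqcup_w\p\TA_w$ that have the same image in $S^m$. We call the resulting map $f':V'\to S^m$ the {\bf pruned covering}.

\begin{prop}\label{prop:prune}
Let $f:V\to S^m$ be a tame covering of degree $D+1$ with a reduction. Then $f'$ is a tame covering of degree $D$, and there is a tame cobordism $W\to S^m\times I$ from $f$ to $f'\sqcup\id_{S^m}$. If the boundary sphere $S^m$ of $W$ is capped with a ball, the result is $V\times I$ with $1$-handles attached to $(V\less\{v\})\times\{1\}$.
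\end{prop}

\begin{proof}
Let $\Gamma:=\bigcup_w\p A_w\subset S^m$. Cut $V\times[0,2]$ open along the cylinders $\p\TA_w\times[1,2]$, and call the result $\overline W$. The two banks of each cut together form a copy of $\p A_w\times J$, where $J=[-1,1]$. Here $t\in J$ lies at height $1+|t|$, and $t>0$ is the bank on the side of $\TA_w$. The space $\overline W$ is homeomorphic to $V\times[0,2]$, in such a way that $\p A_w\times J$ becomes a bicollar of $\p\TA_w$ in the top boundary.

Define $W$ by gluing along the map $\bigsqcup_w\p A_w\times J\to\Gamma\times J$. Then $f\times\id$ induces a map $F:W\to S^m\times[0,2]$. At heights less than $1$ it is $f\times\id$. At heights greater than $1$ the balls $\TA_w$ reassemble into one copy of $S^m$ and the rest becomes $V'$, so there $F=(f'\sqcup\id)\times\id$.

To identify $W$, let $R$ be the complement in $S^m$ of slightly smaller open balls inside the $A_w$. Then $R$ is a manifold, and it is also the mapping cylinder of $\bigsqcup_w\p A_w\to\Gamma$. Therefore a collar of $\bigsqcup_w\p A_w\times J$ in $\overline W$ becomes $R\times J$ after the gluing, and
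$$
W\;\cong\;\overline W\cup_{\p R\times J}(R\times J).
$$
Thus $W$ is a manifold away from $v\times[0,2]$. Its boundary sphere is the union of $R\times\{1\}$ with the balls $\TA_w$. A ball that caps this sphere forms a ball together with $R\times J$, and this ball meets $\overline W$ in the disjoint $m$-balls $\TA_w\cup(\p A_w\times J)$. Attaching a ball along $k$ disjoint $m$-balls is the same as attaching $k-1$ handles of index $1$.

It remains to compute the local degrees of $F$. Away from $\Gamma\times J$ they are those of $f\times\id$. Suppose that $y\in\Gamma$ lies in exactly $j$ of the balls $A_w$. Since $f$ is unramified along the lifts, counting preimages of a nearby generic point shows that the local degree at $(y,t)$ is
$$
1\ \text{ for } t>0,\qquad j\ \text{ for }t=0,\qquad j-1\ \text{ for }t<0 .
$$
The points that lie in at least $j$ balls form the union of the cells dual to the $(j-1)$-simplices of $T$, which has dimension $m-j+1$. So the sets $\{t=0\}$ and $\{t<0\}$ above have codimension $j$ and $j-1$ in $W$, and the second has codimension $j-1$ in $V'$. Hence $F$ and $f'$ are tame branched coverings.
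\end{proof}

\subsection{Cancelling handles}\label{ss:cancel}

For a covering $f:V\to N$ put $N^\circ:=N\less\{\bar v\}$ and $V^\circ:=f^{-1}(N^\circ)$.

\begin{lemma}\label{le:loop}
Let $f:V\to N$ be generic, of dimension $m\ge3$ and degree $d\ge3$. Suppose that $V^\circ$ and $N^\circ$ are connected and that $\pi_1(V^\circ)\to\pi_1(N^\circ)$ is onto. Let $\lambda\subset V^\circ$ be an embedded circle that represents a nontrivial element of the kernel. Then there is a tame cobordism starting at $f$ whose total space is $V\times I$ with one $2$-handle attached along a circle isotopic to $\lambda$ in $V^\circ$.
\end{lemma}

\begin{proof}
Let $B\subset N^\circ$ be the branch set. A {\it lasso} is a based loop in $N^\circ\less B$ that runs along an arc to a generic point of $B$, goes around it, and returns along the arc. Its monodromy is a transposition. Lassos generate the kernel of $\pi_1(N^\circ\less B)\to\pi_1(N^\circ)$. The orbits of this kernel on the sheets define an unbranched covering of $N^\circ$ through which $f$ factors, and this covering is trivial by hypothesis. So the lassos generate a transitive group, which must be the full symmetric group. By conjugating one lasso, we find that {\it every transposition is the monodromy of a lasso}.

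\step{1}{After an isotopy of $\lambda$, the map $f$ embeds $\lambda$ as the boundary of a locally flat disc $E\subset N^\circ$ that meets $B$ transversally in finitely many interior points, all of them generic points of $B$.}

By general position we may assume that $f$ embeds $\lambda$ onto a circle $\ell\subset N^\circ\less B$. This circle is null-homotopic. If $m\ge4$ it is therefore isotopic to a trivial circle, and bounds a locally flat disc.

If $m=3$, then $\ell$ can be unknotted by finitely many crossing changes. Each of them pushes a small piece of $\ell$ along an arc $c$ from $\ell$ to $\ell$, and then through $\ell$. We may take $c$ disjoint from $B$. If the lift of $c$ that starts on $\lambda$ does not end on $\lambda$, then this move lifts to an isotopy of $\lambda$. If it does end on $\lambda$, insert into $c$ a thin lasso whose monodromy moves the sheet in question. This does not change the isotopy class of $c$ relative to $\ell$, and it puts us in the first case. So again we may assume that $\ell$ bounds a disc.

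In both cases a small move of the disc relative to $\ell$ puts it in general position with $B$.

\step{2}{We may assume that the component of $f^{-1}(E)$ containing $\lambda$ has at least three sheets.}

Number the sheets over a base point in $\ell$ so that $\lambda$ lies in sheet $1$. The component has more than one sheet, since $\lambda$ is not null-homotopic. Suppose that its sheets are $1,2$. Choose a lasso with monodromy $(2\,3)$ whose arc is embedded and meets $E$ only at the base point. This is possible by general position if $m\ge4$. If $m=3$, we push the other intersection points off $E$ along paths in $E\less B$.

Enlarge $E$ by a thin band along the arc together with a small disc transverse to $B$. Sheet $1$ is unramified over the added part. So the lift of the new boundary circle through sheet $1$ is closed and isotopic to $\lambda$, and its component now contains the sheets $1,2,3$.

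\step{3}{There is a subdisc $E_0\subset E$, containing exactly two points of $B$, such that $f^{-1}(E_0)$ has an annulus component whose core is isotopic to $\lambda$.}

A system of disjoint arcs in $E$ from the base point to the points of $E\cap B$ gives a sequence of transpositions. Their product is the monodromy of $\ell$, which fixes $1$. Changing the system of arcs changes the sequence by Hurwitz moves. By Step~2 and Lemma~\ref{le:hurwitz}, we can arrange that the first two terms both equal $(1\,a)$ and that all other terms fix $1$.

Let $E_0$ be a disc in the interior of $E$ that encloses the first two branch points along their arcs. The sheets $1,a$ form an annulus over $E_0$. Over $E\less{\rm int}\,E_0$ the monodromy fixes sheet $1$, so this sheet is an annulus that joins $\lambda$ to a boundary circle of the first one.

\step{4}{The required cobordism exists.}

A small neighbourhood $\beta$ of $E_0$ is a ball $E_0\times[-1,1]^{m-2}$ that meets $B$ in two parallel discs. Its preimage consists of $d-2$ copies of $\beta$ and one double covering.

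Let $H=[-1,1]^2\times[-1,1]^{m-1}$, and let $\iota$ be the involution that reverses one coordinate in each of the two factors. Then $H\to H/\iota$ is a double covering of an $(m+1)$-ball branched along a standard disc. Its restriction to the attaching region $\p[-1,1]^2\times[-1,1]^{m-1}$ is isomorphic to the double covering of $\beta$.

Attach $H/\iota$ to $N\times I$ along $\beta\times\{1\}$. Upstairs, attach $H$ to $V\times I$ along the double covering, and attach a copy of $H/\iota$ along each of the other $d-2$ components. Attaching a ball along a boundary ball does not change a manifold. So the target is again $N\times I$, and the source is $V\times I$ with a $2$-handle attached along the core of the annulus. The new ramified points have local degree $2$ and form a set of codimension two, so the cobordism is tame.
\end{proof}

\begin{prop}\label{prop:cancel}
Let $V\less\{v\}$ be connected, of dimension $m\ge3$. Let $W$ be obtained from $V\times I$ by attaching $1$-handles to $(V\less\{v\})\times\{1\}$, and let $V'$ be its top boundary. Let $f':V'\to N$ be a tame covering of degree at least $3$. Suppose that either
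\begin{enumerate}
\item[(a)] $N=S^m$, or
\item[(b)] $f'$ extends to a map $G:W\to N$ with $G^{-1}(\bar v)=v\times I$, such that the restriction $(V\less\{v\})\times\{0\}\to N^\circ$ is surjective on fundamental groups.
\end{enumerate}
Then there is a tame cobordism $W'\to N\times I$ starting at $f'$ such that $W\cup_{V'}W'\cong V\times I$, by a homeomorphism that is the identity on $V\times\{0\}$ and respects the product structure near $v$.
\end{prop}

\begin{proof}
We use induction on the number of handles. By Lemmas~\ref{le:gp} and~\ref{le:mod}~(ii), we may assume after a tame concordance that $f'$ is generic.

Choose a circle $\lambda\subset (V')^\circ$ that runs once over one of the handles and closes up in the complement of the handles. It meets the belt sphere of this handle transversally in one point, so it is not null-homotopic. In case (a) the space $N^\circ$ is simply connected. In case (b), the map $f'$ is $\pi_1$-surjective already on the complement of the handles, so we can choose the closing arc to make $f'(\lambda)$ null-homotopic in $N^\circ$.

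Lemma~\ref{le:loop} now gives a tame cobordism consisting of a $2$-handle attached along $\lambda$, up to isotopy. Whatever its framing, this handle cancels the $1$-handle \cite[Ch.~6]{RS}. In case (b), the projections of the added cobordisms to $N$ extend $G$. So the hypotheses hold again with one handle fewer.
\end{proof}

\begin{thm}\label{thm:destab}
Let $f:V\to S^m$ be a tame covering of degree $D+1$, where $V\less\{v\}$ is connected, $D\ge m\ge3$ and $D\ge\deg_vf$. Then there is a tame covering $f'':V\to S^m$ of degree $D$ that agrees with $f$ near $v$. Moreover there is a tame cobordism from $f$ to $f''\sqcup\id_{S^m}$ whose total space is $V\times I$ with an open ball removed.
\end{thm}

\begin{proof}
After a tame concordance, $f$ is generic by Lemmas~\ref{le:gp} and~\ref{le:mod}~(ii). Choose a reduction by Proposition~\ref{prop:red}, and let $W$ be the cobordism to $f'\sqcup\id$ from Proposition~\ref{prop:prune}. Apply Proposition~\ref{prop:cancel}~(a) to the capped manifold $W$ and the covering $f'$, which has degree $D\ge3$. Stack the resulting cobordism on $W$, using a product on the extra sphere.
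\end{proof}

\section{From maps to branched coverings}

We first remove the tameness hypothesis by applying Theorem~\ref{thm:destab} to links. Coverings of a ball are constructed in Theorem~\ref{thm:ball}, and Theorems A and B are proved in \S\ref{ss:A}. The last subsection contains the obstructions.

\subsection{Taming}\label{ss:tame}

For each $\ell\ge1$ fix a simple covering $q_\ell:B^2\to B^2$ of degree $\ell$, that is, a PL model of a generic polynomial of degree $\ell$.

\begin{lemma}\label{le:cone}
Every tame covering $g:S^{k-1}\to S^{k-1}$ extends to a tame covering $B^k\to B^k$.
\end{lemma}

\begin{proof}
Let $\ell$ be the degree of $g$. If $\ell\le k$, the cone on $g$ is tame. This includes the case $k=1$. So let $\ell>k$.

If $k=2$, use $q_\ell$. If $k=3$, then $g$ is tamely concordant to a simple covering by Lemmas~\ref{le:gp} and~\ref{le:mod}~(ii). By the classical theorem of L\"uroth and Clebsch (see \cite{BE2}), any two simple coverings $S^2\to S^2$ of the same degree differ by homeomorphisms of the source and target. So this covering is equivalent to the boundary of the tame covering $q_\ell\times\id_I$, and the homeomorphisms extend over the balls.

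If $k\ge4$, apply Theorem~\ref{thm:destab} with $m=k-1$ and no marked point, $\ell-k$ times. This gives a tame cobordism from $g$ to the disjoint union of a covering $S^{k-1}\to S^{k-1}$ of degree $k$ with $\ell-k$ homeomorphisms. Its total space is $S^{k-1}\times I$ with $\ell-k$ balls removed. Coning off each component of the far end gives a tame covering of $B^k$ by $B^k$.
\end{proof}

\begin{prop}\label{prop:tame}
Every covering has a tame modification. Hence every covering is concordant to a generic one.
\end{prop}

\begin{proof}
Build the modification by induction on the dimension of the cells. The frozen cells other than $D(v)$ are tame, since $f$ is the cone on a generic covering near $v$. On the boundary of any other cell the map already constructed is tame by Lemma~\ref{le:mod}~(i), and so it extends by Lemma~\ref{le:cone}. The second claim follows from Lemmas~\ref{le:gp} and~\ref{le:mod}~(ii).
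\end{proof}

\subsection{Coverings of a ball}\label{ss:ball}

\begin{thm}\label{thm:ball}
Let $X$ be a connected oriented manifold of dimension $k\ge2$, and let $g:\p X\to S^{k-1}$ be a branched covering of degree $d\ge k$. Then $g$ extends to a branched covering $X\to B^k$.
\end{thm}

\begin{proof}
The case $k=2$ is classical. Extend $g$ over one disc for each boundary circle by the maps $q_\ell$. Slitting two sheets along an arc and regluing them crosswise adds a tube to the total space. Since $d\ge2$, we can use this to make the surface connected and then to give it the genus of $X$. The classification of surfaces identifies it with $X$ relative to the boundary.

Now let $k\ge3$. By Proposition~\ref{prop:tame}, $g$ is concordant to a generic covering. Placing this concordance on a collar, we may assume that $g$ is generic. Let $V:=X\cup(v*\p X)$.

We first construct a marked covering $V\to S^k$ by Alexander's method. Regard $B^k$ as a simplex in $\R^k\subset S^k$. Triangulate $X$ so that $\p X$ is a full subcomplex on whose simplices $g$ is linear. Send the interior vertices to generic interior points of $B^k$ and extend linearly. This embeds every $k$-simplex. On each simplex whose orientation is reversed, replace the map by a homeomorphism onto the closed complement of its image in $S^k$, with the same boundary values. Finally, map $v*\p X$ to the closed complement of $B^k$ by the cone on $g$. The result is a marked covering with local degree $d$ at $v$.

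Make this covering tame by Proposition~\ref{prop:tame}. As long as its degree $D+1$ exceeds $d$, we have $D\ge d\ge k$, so Theorem~\ref{thm:destab} lowers the degree by one. We end with a covering $f:V\to S^k$ of degree $d$ that is the cone on $g$ near $v$. Then $f^{-1}(\bar v)=\{v\}$. Removing small cone neighbourhoods of $v$ and $\bar v$ leaves a covering $X\to B^k$ with boundary $g$.
\end{proof}

\subsection{Construction and classification of coverings}\label{ss:A}

\begin{proof}[Proof of Theorem A]
We begin by coning off the boundary, if there is one. After a homotopy, $f$ is a product on collars of the boundaries and maps the rest of $M$ to the rest of $N$. By Proposition~\ref{prop:tame} there is a concordance from $f|_{\p M}$ to a generic covering. This concordance followed by its reverse is homotopic to the product relative to the ends. Inserting both into the collar, and then discarding the outer part of the collar, reduces us to the case that $f|_{\p M}$ is generic.

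Let $V:=M\cup(v*\p M)$ and $\widehat N:=N\cup(\bar v*\p N)$, and extend $f$ by coning. If $M$ is closed, put $V:=M$ and $\widehat N:=N$. After a homotopy away from $v$, the map $f:V\to\widehat N$ is simplicial, $f^{-1}(\bar v)=\{v\}$, and $f$ is a covering on the star of $v$. Choose derived subdivisions for which $f$ is simplicial, and put
$$
X(\tau):=f^{-1}(D(\tau))\qquad\text{for each simplex }\tau\text{ of }\widehat N .
$$
If $\bar v\in\tau$, then $X(\tau)\to D(\tau)$ is already a covering, and we leave it unchanged throughout. For the other $\tau$, Cohen's theorem on simplicial maps \cite{Co} says that $X(\tau)$ is a manifold of the same dimension as $D(\tau)$, with boundary $\bigcup_{\tau'>\tau}X(\tau')$. An orientation of $D(\tau)$ orients $X(\tau)$, because $f$ is oriented, and $X(\tau)\to D(\tau)$ has degree $d$.

\step{1}{After attaching $1$-handles to $V\times I$ away from $v$, the top boundary $V'$ has a decomposition into pieces $X'(\tau)$ with the same properties, such that for $\bar v\notin\tau$ and $k=\dim D(\tau)$:
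\begin{itemize}
\item if $k=0$, then $X'(\tau)$ consists of $d$ positive points;
\item if $k=1$, then $X'(\tau)$ consists of $d$ arcs;
\item if $k\ge2$, then $X'(\tau)$ is connected.
\end{itemize}}

Each component of $X(\tau)$ contains a point, interior to an $n$-simplex of $V$, near which the decomposition of $V$ is the product of $\R^k$ with the decomposition of the simplex $\tau$ into dual cells near its barycenter. Given two such points, remove a small product ball around each. Glue the two boundary spheres by a map that is the identity in the $\tau$-direction and is compatible with the orientations relative to $D(\tau)$. For $k\ge1$ this is always possible, by using a reflection of $\R^k$ if necessary. For $k=0$ it is possible when the two points have opposite signs.

This operation attaches a $1$-handle to $V\times I$. It performs a $0$-surgery on $X(\tau)$ if $k\ge1$, and deletes the two points if $k=0$. The only other pieces that change are the $X(\tau')$ with $\tau'<\tau$. These have higher dimension, and they remain manifolds with the stated boundaries and orientations.

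We treat the cells in order of increasing $k$. For $k=0$, cancel points of opposite sign until $d$ positive points remain. For $k=1$, the orientations then force $X(\tau)$ to consist of some circles and $d$ arcs, each of which runs from one end of $D(\tau)$ to the other. Join each circle to an arc. For $k\ge2$, join all the components.

\step{2}{Let $W$ be the union of $V\times I$ with these handles. There is a map $G:W\to\widehat N$ that equals $f$ on $V\times\{0\}$ and near $v\times I$, has $G^{-1}(\bar v)=v\times I$, and restricts to a tame covering of degree $d$ on $V'$.}

We define coverings $X'(\tau)\to D(\tau)$ of degree $d$ by induction on $k$. For $k=0$ there is no choice, and for $k=1$ we map each arc homeomorphically. For $k\ge2$, the maps on the faces form a branched covering $\p X'(\tau)\to\p D(\tau)$ of degree $d\ge n\ge k$. It extends by Theorem~\ref{thm:ball}. These maps fit together to give a marked covering $V'\to\widehat N$.

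The handles in Step~1 are products, so $W$ is also decomposed into pieces indexed by the simplices $\tau$, extending the decompositions of its two ends. Since the cells $D(\tau)$ are contractible, the maps on the two ends extend, piece by piece, to a map $G$ that sends each piece into its cell. On the pieces with $\bar v\in\tau$ we take $G$ to be constant along $I$. The other cells do not contain $\bar v$. Finally, add to the top of $W$ the concordance to a tame covering given by Proposition~\ref{prop:tame}.

\step{3}{The map $f$ is homotopic to a branched covering.}

Since $f$ is surjective on fundamental groups and $d\ge3$, Proposition~\ref{prop:cancel}~(b) applies. It extends $G$ to a map $V\times I\to\widehat N$ that starts at $f$, ends at a tame covering, is constant along $I$ near $v$, and has $v\times I$ as the preimage of $\bar v$. Remove small cone neighbourhoods of $v$ and $\bar v$, and identify what remains with $M$ and $N$ by stretching collars. This gives a homotopy relative to $\p M$ from $f$ to a branched covering. If $M$ is closed, Lemma~\ref{le:gp} makes the covering generic, and hence simple.
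\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\mathcal M$ be the semisimplicial set of continuous maps $M\times\Delta^k\to N\times\Delta^k$ that respect faces and lie in the component of $f$. Since the faces of $\Delta^k$ are contractible, projection to $N$ is a homotopy equivalence from $\mathcal M$ to the singular complex of $\Map_f(M,N)$. Both $\mathcal M$ and $\Br_f(M,N)$ satisfy the Kan condition, because a simplex is homeomorphic to the product of any of its horns with an interval.

It therefore suffices to show that, for $0\le k\le d-n$, a $k$-simplex of $\mathcal M$ whose faces are branched coverings is homotopic relative to its boundary to a branched covering. Such a simplex is a $\pi_1$-surjective map of degree $d$ between manifolds of dimension $n+k\le d$, and it is a branched covering on the boundary. So this follows from Theorem~A.
\end{proof}

\begin{cor}\label{cor:targets}
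Let $M$ and $N$ be closed connected manifolds of dimension $n\ge3$.
\begin{enumerate}
\item[(i)] If $M$ is oriented, it is a simple covering of $S^n$ in each degree $d\ge n$.
\item[(ii)] If $n$ is even and $M$ is not orientable, it is a simple covering of $\R P^n$ of degree $n$ or $n+1$.
\item[(iii)] If $n=2k$ and $M$ is oriented, it is a covering of $\C P^k$ if and only if $\langle x^k,[M]\rangle>0$ for some $x\in H^2(M;\Z)$. Every value $\langle x^k,[M]\rangle\ge n$ occurs as the degree of a covering.
\item[(iv)] An oriented $N$ is the base of a covering by every oriented $M$ if and only if its universal cover is a rational homology sphere. In that case one degree works for all $M$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) holds because $M$ has maps to $S^n$ of all degrees. For (ii), take a map $M\to\R P^n$ that classifies $w_1(M)$. It is oriented and $\pi_1$-surjective, and changing it on a ball by the double covering $S^n\to\R P^n$ changes its degree by $\pm2$. For (iii), each class $x$ is induced by a map to $\C P^k$, whose degree is $\langle x^k,[M]\rangle$, and we may replace $x$ by a multiple.

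In (iv), a map $S^n\to N$ of nonzero degree forces $\pi_1(N)$ to be finite and the universal cover $\widetilde N$ to be a rational homology sphere. Conversely, if $\widetilde N$ is a rational homology sphere, then by Serre's theorem there is a map $S^n\to\widetilde N$ of some degree $e\ge n$. Compose it with a map $M\to S^n$ of degree one, apply Theorem~A, and project to $N$.
\end{proof}

Part (iii) extends the four dimensional criterion of \cite{PZ2}. Part (iv) determines in all dimensions the closed oriented universal bases studied in \cite{HKM}.

\subsection{Obstructions below the stable range}

We recall the transfer from \cite{BE1}. Let $f:M\to N$ be a covering of degree $d$ between closed connected oriented manifolds. Its Galois closure is a polyhedron $\widetilde M$ with an action of the symmetric group $S_d$, such that $\widetilde M/S_d=N$ and $\widetilde M/S_{d-1}=M$. Let $\pi:\widetilde M\to N$ and $\pi_1,\dots,\pi_d:\widetilde M\to M$ be the projections.

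Take coefficients in a field in which $d!$ is invertible. Then $\pi^*$ identifies $H^*(N)$ with the invariants in $H^*(\widetilde M)$, so we can define $t:H^*(M)\to H^*(N)$ by
\begin{equation}\label{eq:transfer}
\pi^*t(x)=\pi_1^*x+\dots+\pi_d^*x .
\end{equation}
This map is $H^*(N)$-linear and takes the orientation class of $M$ to that of $N$. Hence it is Poincar\'e dual to $f_*$, and depends only on the homotopy class of $f$.

\begin{proof}[Proof of Proposition C]
For (i), let $M$ be the connected sum of the torus $T^n$ with $d$ copies of $N$. Let $f$ collapse the torus summand and have degree one on each copy of $N$. Let $x_1,\dots,x_n\in H^1(M;\Q)$ come from a basis of $H^1(T^n;\Q)$, and write $x_S:=\prod_{i\in S}x_i$. If $S$ is a proper nonempty subset of $\{1,\dots,n\}$, then $x_S$ is dual to a cycle of positive dimension in the torus summand, so $t(x_S)=0$. On the other hand, $t(x_1\cdots x_n)\ne0$.

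Suppose that $f$ is homotopic to a covering. The sum of $\pi_{j(1)}^*x_1\cdots\pi_{j(n)}^*x_n$ over all injections $j:\{1,\dots,n\}\to\{1,\dots,d\}$ is zero, because there are none. By \eqref{eq:transfer} and M\"obius inversion on the partitions $P$ of $\{1,\dots,n\}$, this sum equals
$$
\sum_P\;\pm\prod_{S\in P}(|S|-1)!\;\pi^*t(x_S)\;=\;\pm(n-1)!\;\pi^*t(x_1\cdots x_n)\;\ne\;0 .
$$
This contradiction proves (i).

For (ii), put $k=(p-1)/2$, so that $n=8k$. Let $\xi$ be an oriented vector bundle of rank $4k+1$ over $S^{4k}$ that generates $\pi_{4k}(BSO)$, and let $M$ be its sphere bundle. Then $M$ is $(4k-1)$-connected, its tangent bundle is stably the pullback of $\xi$, and the bundle has a section. The Pontryagin class $p_k(\xi)$ is $(2k-1)!$ or $2(2k-1)!$ times a generator \cite{Ke}, so it is nonzero mod $p$.

By Wu's formula \cite[\S19]{MS}, the Steenrod operation $\mathcal P^1:H^{4k}(M;\Z/p)\to H^{8k}(M;\Z/p)$ is multiplication by $\pm k\,p_k(M)$. Hence $\mathcal P^1x\ne0$ for some $x$. If $M\to S^n$ were a covering of degree $d<p$, then $t$ would be defined mod $p$, and would commute with $\mathcal P^1$ by \eqref{eq:transfer}. But $t(x)=0$, while $t$ is injective in degree $n$. So $d\ge p=\frac n4+1$.
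\end{proof}

\begin{rmk}\rm
We do not characterize the maps of degree $d<n$ that are homotopic to branched coverings, and we do not claim that the connectivity in Theorem~B is optimal when $d>n$. The branch sets that we construct are in general singular. By \cite{BE1}, this cannot be avoided in high dimensions. \er
\end{rmk}

\appendix
\numberwithin{thm}{section}
\section{Colourings and Hurwitz systems}\label{app}

The two lemmas below are of a familiar kind; see \cite{IJ} for extensions of colourings and \cite{BE2} for normal forms of Hurwitz systems. We prove the versions that we need. A colouring of the vertices of a complex is {\bf proper} if adjacent vertices have different colours.

\begin{lemma}\label{le:colour}
Let $L$ be a triangulated PL $(k-1)$-sphere, properly coloured from a set of at least $k+1$ colours. Then $L$ is the boundary of a triangulated PL $k$-ball, in which it is a full subcomplex, and over which the colouring extends properly with the same set of colours.
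\end{lemma}

\begin{proof}
If $k=0$, then $L$ is empty and we take one vertex. In general, fix a colour $c$ and form the cone $a*L$, giving $a$ the colour $c$. The only edges that violate properness are the edges $aw$ with $w\in L$ of colour $c$. No two of these vertices $w$ are adjacent, so the stars $aw*L_w$ of these edges have disjoint interiors. Here $L_w$ is the link of $w$ in $L$.

Each $L_w$ is a $(k-2)$-sphere that does not use $c$. By induction it bounds a properly coloured ball $B_w$ that does not use $c$ and contains $L_w$ as a full subcomplex. Replace each star $aw*L_w$ by the suspension $\{a,w\}*B_w$, which is a $k$-ball with the same boundary. The result is properly coloured, and $L$ is still full.
\end{proof}

A {\bf Hurwitz move} replaces two adjacent terms $(\alpha,\beta)$ in a sequence of transpositions by $(\alpha\beta\alpha,\alpha)$ or by $(\beta,\beta\alpha\beta)$. It preserves the product of the sequence and the group that it generates.

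\begin{lemma}\label{le:hurwitz}
Suppose that the product of a sequence of transpositions fixes $1$, and that the orbit of $1$ under the group they generate has at least three elements. Then Hurwitz moves take the sequence to one whose first two terms both equal $(1\,a)$, for some $a$, and whose other terms fix $1$.
\end{lemma}

\begin{proof}
Among all equivalent sequences, choose one in which the number $j$ of terms that move $1$ is least. Then $j>0$. If $\alpha$ fixes $1$ and $\beta$ does not, the move $(\alpha,\beta)\mapsto(\alpha\beta\alpha,\alpha)$ preserves $j$. So we may assume that the sequence begins with $(1\,a_1),\dots,(1\,a_j)$.

If $a_i\ne a_{i+1}$ for some $i$, the same move replaces these two terms by $(a_i\,a_{i+1}),(1\,a_i)$, which lowers $j$. Hence all the $a_i$ equal one letter $a$. Since the product fixes $1$, the number $j$ is even.

Suppose that $j\ge4$. By the assumption on the orbit, some later term is $(a\,b)$ with $b\ne1$. A pair of equal adjacent terms can be moved past any term $\gamma$ in two ways: leaving all three terms unchanged, or conjugating the pair by $\gamma$ and leaving $\gamma$ unchanged. Move the last pair $(1\,a),(1\,a)$ to the right, conjugate it by $(a\,b)$, and move it back. The sequence now contains the adjacent terms $(1\,a),(1\,b)$, so $j$ can be lowered. Therefore $j=2$.
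\end{proof}

\end{document}
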